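# Traveling waves of every period near plane Poiseuille flow at high Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every streamwise period and every sufficiently small viscosity $\nu$, we construct a nontrivial traveling wave of the Navier–Stokes equations in a pressure-driven channel with no-slip walls. It has amplitude of order $\nu^{1/3}$ and lies at distance of order $\nu^{1/6}$ from Poiseuille flow, which is linearly stable in this regime. This justifies the predictions of strongly nonlinear critical layer theory. It also shows that Poiseuille flow is not globally stable at high Reynolds number in any periodic channel.

## 1. Introduction

Fix $\alpha>0$. Let $\mathbb T=\mathbb R/(2\pi/\alpha)\mathbb Z$ and $D=\mathbb T\times(-1,1)$. We consider

$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla P=\nu\Delta\mathbf u+2\nu\mathbf e_1,\qquad \operatorname{div}\mathbf u=0,\qquad \mathbf u|_{y=\pm1}=0,\tag{1.1}$$

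with $\mathbf u$ and $P$ periodic in $x$. Plane Poiseuille flow is the solution $\mathbf U=(1-y^2,0)$. A classical question [15] is whether this flow sustains finite-amplitude waves where it is linearly stable.

### Previous results

*Stability.* Linear instability for long waves was proved by Grenier, Guo and Nguyen [11]. For fixed $\alpha$ and small $\nu$ the flow is linearly stable (Almog and Helffer [1]). For period $2\pi$ it is nonlinearly stable under Sobolev perturbations that are small compared with $\nu^{2/3}$ (Chen, Li, Shen and Zhang [7]).

*Rigorous traveling waves.* Chen, Wu and Zhang [8] constructed neutral modes for boundary layers. Bian, Grenier and Haragus [5] studied Hopf bifurcation in a strip. The strongest result for (1.1) that I know is due to Li, Wang and Zhang [14]. For small $\alpha$, they obtain local branches of traveling waves near the two neutral viscosities $\nu\sim\alpha^7$ and $\nu\sim\alpha^{11}$. Even the direction of these branches is known only numerically [4]. These results give no waves for fixed $\alpha$ and $\nu\to0$. Castro and Lear [6] constructed waves near Poiseuille flow for the Euler equations.

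*Formal theory.* Nonlinear critical layers were introduced by Benney and Bergeron [3], Davis [9] and Haberman [12]. The strongly nonlinear theory of Smith and Bodonyi [17] predicts waves with wavenumber of order one and amplitude $\nu^{1/3}$. See Deguchi and Walton [10] for plane Poiseuille flow, including numerical evidence, and Kumar and Walton [13]. To my knowledge, the existence of these waves has not been proved.

### New results

By Lemma 1 below, there is a unique $a_*\in(0,1)$ for which

$$\phi''-\alpha^2\phi+\mathrm{p.v.}\frac{2}{a_*^2-y^2}\,\phi=0$$

has a positive solution $\phi_*\in H^1_0(-1,1)$. Normalize it by $\phi_*(a_*)=1$, and put $c_*=1-a_*^2$. Define

$$I_*(s)=\frac1{2\pi}\int_0^{2\pi}\!\sqrt{s+\cos t}\,dt,\qquad J_*=\lim_{s\to\infty}\Big(4\sqrt s-2\int_1^s\frac{dt}{I_*(t)}\Big),\qquad A_*=\Big(\frac{8c_*J_*^2}{\alpha a_*\phi_*'(1)^4}\Big)^{1/3}.$$

The limit exists because $1/I_*(t)=t^{-1/2}+O(t^{-3/2})$. By Jensen's inequality, $4I_*(s)-2\int_1^s1/I_*$ is nondecreasing, so $J_*\ge4I_*(1)>0$.

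**Theorem.** *For every $\alpha>0$ there is $\nu_0>0$ such that, for every $0<\nu<\nu_0$, problem (1.1) has a smooth traveling wave solution $\mathbf u(x-ct,y)$. As $\nu\to0$ we have $c\to c_*$ and, uniformly in $D$,*

$$\begin{aligned}u_1&=1-y^2-\nu^{1/6}J_*\sqrt{A_*/a_*}\,\big(1-\max(|y|,a_*)\big)+o(\nu^{1/6}),\\ u_2&=\nu^{1/3}\alpha A_*\phi_*(y)\sin\alpha x+o(\nu^{1/3}).\end{aligned}$$

*Moreover, $\|\mathbf u-\mathbf U\|_{H^1}\le C\nu^{1/12}$.*

**Corollary.** *Fix any period.*

1. *For all small $\nu$, Poiseuille flow is not globally attracting. Any ball about $\mathbf U$ contained in its basin of attraction has radius at most $C\nu^{1/6}$ in $L^2$ or $L^\infty$, and at most $C\nu^{1/12}$ in $H^1$.*
2. *The number of traveling waves, modulo translations, tends to infinity as $\nu\to0$.*

The first statement is immediate. For the second, apply the theorem to $\alpha,2\alpha,\dots,n\alpha$; the limiting speeds are distinct by Lemma 1. Both statements also hold in three-dimensional periodic channels, since planar solutions are solutions there. We make no claim about uniqueness or stability of the waves.

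### Method

The key idea of [8] is to replace the singular Rayleigh operator at a real wave speed $c$ by the operator at $c+ic_0$. The shift represents the smoothing in the critical layer, and the error it creates is corrected afterwards.

We use this idea nonlinearly. Here the smoothing comes from a row of cat's eyes of width $\varepsilon=\nu^{1/6}$, so we shift by $i\varepsilon$. We keep only the real part of the shifted potential, because such a layer has no phase jump at leading order.

The resulting error is as large as the wave itself in $L^1$. We show that it concentrates in the critical layers, and that its limit there is odd. It is therefore negligible in $H^{-1}$, and Schauder's theorem applies. The limit is identified by a weak form of the Prandtl–Batchelor argument [2].

The amplitude is selected by an exact momentum identity, which balances the mean vorticity jump against the Reynolds stress of the wall layers. A formal use of vorticity jumps for this purpose appears in [13]. The proof uses only standard functional analysis and elliptic theory.

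## 2. Notation and two linear problems

Throughout, $\nu$ is small and

$$\varepsilon=\nu^{1/6},\qquad\delta=\nu^{1/2}=\varepsilon^3,\qquad L=\log(1/\varepsilon),\qquad z=1-y,\qquad z_*=\delta L^2 .$$

Implicit constants depend only on $\alpha$. The measure $dx$ on $\mathbb T$ has mass one. We write $\langle p\rangle$ for the $x$-average of $p$, and

$$p_{\ne}=p-\langle p\rangle=\sum_kp_k(y)e^{ikx}.$$

Sums over $k$ run over $\alpha\mathbb Z\setminus\{0\}$. Functions on $D$ are real.

Set $(\mathcal Sp)(x,y)=-p(x+\pi/\alpha,-y)$, and call $p$ *symmetric* if $\mathcal Sp=p$. Then $\langle p\rangle$ is odd, and each $p_k$ is even or odd.

For a stream function $\Psi$, put $v=-\Psi_x$ and $\mathcal T=\Psi_y\partial_x+v\partial_y$. It suffices to find $c$ and $\Psi\in H^3(D)$ such that $\omega=\Delta\Psi$ satisfies

$$\mathcal T\omega=\nu\Delta\omega,\qquad \nu\langle\omega\rangle'+2\nu=\langle v\omega\rangle,\qquad\nabla\Psi|_{y=\pm1}=(0,-c).\tag{2.1}$$

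Then $\mathbf u=(c+\Psi_y,v)$ is a traveling wave of (1.1). The second equation is the averaged streamwise momentum equation and makes the pressure periodic. Smoothness follows from Stokes regularity.

The Dirichlet Green function $\Gamma_k$ of $\partial_y^2-k^2$ on $(-1,1)$ satisfies, by its explicit formula,

$$|\partial_y\Gamma_k(y,y')|\lesssim e^{-|k||y-y'|},\qquad|\Gamma_k(y,y')|\lesssim1-|y'|.\tag{2.2}$$

### 2.1. The shifted Rayleigh operator

For $0<a\le1$, put

$$c_a=1-a^2,\qquad W=a^2-y^2,\qquad d=\big||y|-a\big|,\qquad V=\operatorname{Re}\frac{-2}{1-y^2-(c_a+i\varepsilon)}=\frac{-2W}{W^2+\varepsilon^2}.$$

Then $V=Q'$, where

$$Q=Q_{a,\varepsilon}=-\operatorname{Re}\frac{\log(\tilde a+y)-\log(\tilde a-y)}{\tilde a},\qquad\tilde a=(a^2-i\varepsilon)^{1/2}.$$

The map $(a,\varepsilon)\mapsto Q\in L^2$ is continuous up to $\varepsilon=0$, with $Q_{a,0}=-a^{-1}\log\big|\frac{a+y}{a-y}\big|$. For $\varepsilon\ge0$, define $-\partial_y^2+V$ by the form

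$$\mathfrak h[\vartheta]=\int|\vartheta'|^2-Q\,(|\vartheta|^2)',\qquad\vartheta\in H^1_0(-1,1).$$

We have

$$\Big|\int Q\,(|\vartheta|^2)'\Big|\lesssim\|Q\|_2\|\vartheta\|_2^{1/2}\|\vartheta'\|_2^{3/2}.\tag{2.3}$$

So the operator is self-adjoint and bounded below, with compact resolvent. By min–max, its eigenvalues are continuous in $(a,\varepsilon)$. Let $\Lambda=\Lambda(a,\varepsilon)$ be the lowest one.

**Lemma 1.** *The eigenvalue $\Lambda$ is simple, with an even positive eigenfunction $\phi$, and $\phi'(1)\neq0$ if $a<1$. The map $a\mapsto\Lambda(a,0)$ is an increasing bijection from $(0,1)$ onto $(-\infty,0)$.*

*Proof.* Use the quasi-derivative $p=\phi'-Q\phi$, as in [16]. The eigenvalue equation becomes

$$\phi'=Q\phi+p,\qquad p'=-Qp-(Q^2+\Lambda)\phi .$$

The coefficients are integrable, so the initial value problem has unique solutions. This gives simplicity and $\phi'(1)\ne0$. At an interior zero of $\phi$ we have $p\ne0$, and $(e^{-\int Q}\phi)'=e^{-\int Q}p$ shows that $\phi$ changes sign. Since $|\phi|$ is also a minimizer, $\phi$ can be taken positive. It is even by simplicity.

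By scaling, $a^2\Lambda(a,0)$ is the lowest Dirichlet eigenvalue of $-\partial_y^2+Q_{1,0}'$ on $(-1/a,1/a)$. It decreases strictly as the interval grows, because minimizers are positive. It vanishes at $a=1$, where $1-y^2$ is a positive eigenfunction. The last assertion follows. ∎

Define $a_*$ by $\Lambda(a_*,0)=-\alpha^2$. Fix $a_-<a_*<a_+$ in $(0,1)$, close to $a_*$. There is then $\gamma_0>0$ such that, for $a\in[a_-,a_+]$ and small $\varepsilon$, the second eigenvalue exceeds $-\alpha^2+\gamma_0$, and

$$\Lambda>-2\alpha^2,\qquad\Lambda(a_-,\varepsilon)+\alpha^2<-\gamma_0,\qquad\Lambda(a_+,\varepsilon)+\alpha^2>\gamma_0.\tag{2.4}$$

From now on $a\in[a_-,a_+]$, so that $|W|\asymp d$. Direct calculation gives

$$\|V\|_1\lesssim L,\quad\|V\|_2\lesssim\varepsilon^{-1/2},\quad\|V\|_\infty\le\varepsilon^{-1},\quad\|V'\|_2\lesssim\varepsilon^{-3/2},\quad\|2+WV\|_2\lesssim\varepsilon^{1/2}.\tag{2.5}$$

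Normalize $\phi(a)=1$ and set $y_0=(1+a_+)/2$. By simplicity, $\phi\in H^1_0$ depends continuously on $(a,\varepsilon)$, up to $\varepsilon=0$. The equation shows that $\|\phi'\|_\infty\lesssim L$ and that $\phi$ is bounded in $C^2(\{|y|\ge y_0\})$. In particular, $\phi'(1)$ is continuous in $(a,\varepsilon)$.

**Lemma 2.** *For $k\neq0$ and $F\in L^2(-1,1)$, there are unique $\vartheta\in H^2\cap H^1_0$ and $\beta\in\mathbb C$ with*

$$\vartheta''-k^2\vartheta-V\vartheta=F-\beta\phi,$$

*where $\beta=0$ if $|k|>\alpha$, and $\vartheta\perp\phi$ if $|k|=\alpha$. With $n_k(F)=\min(\|F\|_1,|k|^{1/2}\|F\|_{H^{-1}})$,*

$$|\beta|\lesssim n_k(F),\qquad\|\vartheta'\|_\infty\lesssim L\|F\|_1,\qquad|k|\Big\|\frac{\vartheta}{1-y^2}\Big\|_\infty\lesssim n_k(F)+|k|^{1/2}\|F\|_{L^2(|y|>y_0)}.$$

*Proof.* For $|k|=\alpha$, take $\beta=\int F\phi/\int\phi^2$. Put $\|\vartheta\|_{(k)}=\|\vartheta'\|_2+|k|\|\vartheta\|_2$. By (2.3) and the spectral bounds,

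$$\mathfrak h[\vartheta]+k^2\|\vartheta\|_2^2\gtrsim\|\vartheta\|_{(k)}^2$$

on the relevant space. Also $\|\vartheta\|_\infty\lesssim|k|^{-1/2}\|\vartheta\|_{(k)}$. Lax–Milgram gives the solution, with

$$|k|\|\vartheta\|_\infty\lesssim|k|^{1/2}\|\vartheta\|_{(k)}\lesssim n_k(F).$$

The bound on $\vartheta'$ follows from (2.2) and $\|V\|_1\lesssim L$.

Fix $y_0<y_1<y_2<1$ and a cutoff $\chi$ supported in $|y|>y_0$, equal to one for $|y|\ge y_1$. Applying (2.2) to $\chi\vartheta$ gives, for $|y|\ge y_2$,

$$|\vartheta'(y)|\lesssim|k|^{-1/2}\|F\|_{L^2(|y|>y_0)}+|\beta|+|k|^{-1}\|\vartheta\|_\infty+e^{-|k|(y_2-y_1)}\|\vartheta\|_{(k)}.$$

Since $\vartheta(\pm1)=0$, the last estimate follows. ∎

For functions with $\langle\theta\rangle=0$, $\theta_k\in C^1[-1,1]$ and $\theta_k(\pm1)=0$, define

$$\|\theta\|_X=\sum_k\Big(|k|\Big\|\frac{\theta_k}{1-y^2}\Big\|_\infty+L^{-2}\|\theta_k'\|_\infty\Big).$$

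Then $\|\phi\cos\alpha x\|_X\lesssim1$ and $\sum_k|k||\theta_k'(1)|\le2\|\theta\|_X$.

### 2.2. The wall layer

Let $\lambda_k=(k^2-ikc_a/\nu)^{1/2}$, with positive real part. Then

$$\operatorname{Re}\lambda_k\ge|\lambda_k|/\sqrt2,\qquad|k|\le|\lambda_k|\lesssim|k|/\delta,\qquad\nu|\lambda_k|^2\gtrsim|k|.$$

Fix $\gamma>0$, depending only on $\alpha$, such that $\operatorname{Re}\lambda_k\ge2\gamma/\delta$. Set $\rho=e^{\gamma z/\delta}$. For $\langle\Omega\rangle=0$, define

$$\|\Omega\|_B=\sum_k\big(|k|\|\rho\Omega_k\|_1+\delta\|\rho\Omega_k'\|_1\big).$$

Let $\mathcal G\Omega$ solve $\Delta\mathcal G\Omega=\Omega+\mathcal S\Omega$ with zero Dirichlet data. It is symmetric. From (2.2) and $z\lesssim\delta\rho$,

$$\|\mathcal G\Omega\|_X\lesssim\|\Omega\|_B,\qquad\sum_k|k|\|(\mathcal G\Omega)_k\|_\infty\lesssim\delta\|\Omega\|_B,\qquad\int|\langle\theta_x\Omega\rangle|\,dy\lesssim\delta\|\theta\|_X\|\Omega\|_B.\tag{2.6}$$

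**Lemma 3.** *Let $g(x,y)$ and $b(x)$ have zero $x$-average, and put $[g,b]=\sum_k(\|\rho g_k\|_1+|k||b_k|)$. There is a linear solution operator $\Omega=\mathcal W(g,b)$ for*

$$-c_a\Omega_x-\nu\Delta\Omega=g,\qquad\partial_y\mathcal G\Omega|_{y=1}=-b,$$

*with $\langle\Omega\rangle=0$ and*

$$\|\Omega\|_B\le C_0[g,b],\qquad\|\nabla\Omega\|_{L^\infty(z>z_*)}\lesssim\nu^{-1}e^{-\gamma L^2}[g,b].$$

*For fixed $\nu$, it also satisfies*

$$k^2\|\Omega_k\|_1+\|\Omega_k''\|_1\le C_\nu\big(\|g_k\|_1+k^2|b_k|\big).\tag{2.7}$$

*Proof.* We have $(\mathcal G\Omega)_k'(1)=\int P_k\Omega_k\,dy$. Here $P_k=\cosh ky/\cosh k$ if $k/\alpha$ is odd, and $P_k=\sinh ky/\sinh k$ if it is even. In both cases $|P_k|\le1$ and $|P_k-e^{-|k|z}|\lesssim z$. Therefore

$$\kappa_k:=\int P_ke^{-\lambda_kz}dy=\frac1{\lambda_k+|k|}+O(|\lambda_k|^{-2}),\qquad|\kappa_k|\gtrsim|\lambda_k|^{-1}.$$

Define

$$p_k(y)=\frac1{2\nu\lambda_k}\int_{-1}^1e^{-\lambda_k|y-y'|}g_k(y')\,dy',\qquad\Omega_k=p_k-\Big(b_k+\int P_kp_k\Big)\frac{e^{-\lambda_kz}}{\kappa_k}.$$

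This solves both equations. Young's inequality gives

$$|\lambda_k|\|\rho p_k\|_1+\|\rho p_k'\|_1\lesssim\frac{\|\rho g_k\|_1}{\nu|\lambda_k|},\qquad|\lambda_k|\|\rho p_k\|_\infty+\|\rho p_k'\|_\infty\lesssim\frac{\|\rho g_k\|_1}{\nu}.$$

The function $e^{-\lambda_kz}/\kappa_k$ contributes $O(|k|+\delta|\lambda_k|)=O(|k|)$ to the $B$-norm. For $z>z_*$, its contribution to the gradient is

$$O\big(|\lambda_k|^2e^{-z\operatorname{Re}\lambda_k}\big)=O(z^{-2}\rho^{-1})=O(\nu^{-1}\rho^{-1}).$$

These bounds give the first two estimates. They also give (2.7), using $\Omega_k''=\lambda_k^2\Omega_k-g_k/\nu$. ∎

## 3. The fixed point map

Put $M=C_0(1+2\alpha A_*\sup|\phi'(1)|)$, where the supremum is over $a\in[a_-,a_+]$ and small $\varepsilon$. A *state* is a tuple $(\theta,\Omega,\mu,a,A)$ with the following properties:

- $\theta$ is symmetric, $\|\theta\|_X\le\varepsilon^2$ and $\|\theta\|_{H^2}\le1$;
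- $\Omega\in H^1(D)$, $\|\Omega\|_B\le M\varepsilon^2$ and $\|\nabla\Omega\|_{L^2(z>z_*)}\le\nu^4$;
- $\mu\in C[-1,1]$ is odd and $\|\mu\|_\infty\le\varepsilon^{1/2}$;
- $a\in[a_-,a_+]$ and $A\in[A_*/2,2A_*]$.

The states form a nonempty closed convex set $\mathcal K$ in $(X\cap H^2)\times(B\cap H^1)\times C[-1,1]\times\mathbb R^2$. All estimates below, including $o(\cdot)$ terms, are uniform over $\mathcal K$.

**The stream function.** Define an odd function $m$ by $m'(y)=\int_a^y\mu$, and set

$$\psi^I=\varepsilon^2A\phi\cos\alpha x+\theta,\qquad\psi^B=\mathcal G\Omega,\qquad\psi=\psi^I+\psi^B,$$

$$\Psi^0=a^2y-\tfrac13y^3+m,\qquad\Psi=\Psi^0+\psi .$$

Then $\Psi\in C^1(\overline D)$ is symmetric and constant on each wall. By (2.6),

$$\|\psi^I\|_X+\|\psi\|_X\lesssim\varepsilon^2,\qquad\|\psi^B\|_\infty+\|\psi^B_x\|_\infty\lesssim\varepsilon^5,\qquad|m'|\le\varepsilon^{1/2}d.\tag{3.1}$$

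In particular, $|\psi|+|v|\lesssim\varepsilon^2$, $|\psi_y|\lesssim\varepsilon^2L^2$ and $|\partial_y\Psi^0|\asymp d$. The operator $\mathcal T$ commutes with $\mathcal S$, and $\int(\mathcal Tp)q=-\int p\,\mathcal Tq$ for $p,q\in H^1(D)$.

**The wall nonlinearity.** Define

$$\sigma(y)=\nu^{-1}\int_{-1}^y\langle v\Omega\rangle,\qquad N=\big[(\Psi_y+c_a)\Omega_x+v\Omega_y\big]_{\ne}+v\sigma',$$

$$g=-\mathbf 1_{z<z_*}N,\qquad h=-(1+\mathcal S)(\mathbf 1_{z>z_*}N).$$

Both $g$ and $h$ have zero $x$-average. Since $\langle\mathcal T\Omega\rangle=\langle v\Omega\rangle'=\nu\sigma''$,

$$(\mathcal T-\nu\Delta)(\Omega+\sigma)=-c_a\Omega_x-\nu\Delta\Omega+N.\tag{3.2}$$

We claim that

$$\|\sigma\|_\infty\lesssim\varepsilon,\qquad\|\sigma\|_1\lesssim\varepsilon^4,\qquad\|h\|_2\lesssim\nu^3,\qquad\sum_k\|\rho g_k\|_1\lesssim\varepsilon^{5/2}.\tag{3.3}$$

Indeed, $|v_k|\lesssim\varepsilon^2z$ gives $\int z^j|\sigma'|\lesssim\nu^{-1}\varepsilon^4\delta^{j+1}$ for $j=0,1$. This proves the first two bounds. The third follows from $\|h\|_2\lesssim\nu^{-1}\|\nabla\Omega\|_{L^2(z>z_*)}$.

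For the fourth, work on $z<z_*$. There the sup norms of the Fourier coefficients of $\Psi_y+c_a=1-y^2+m'+\psi_y$, including its mean, have sum $O(\varepsilon^{1/2})$. For $v$ the sum is $O(\varepsilon^2z_*)$. By convolution in $k$,

$$\sum_k\|\rho g_k\|_1\lesssim\big(\varepsilon^{1/2}+\varepsilon^2z_*/\delta+\varepsilon^4z_*^2/\nu\big)\|\Omega\|_B\lesssim\varepsilon^{5/2}.$$

**The interior vorticity.** Let $\mathcal H$ be the space of $H^1(D)$ functions that are constant on each wall. By Lax–Milgram, there is a unique $w\in\mathcal H$ with $\int w=0$ such that

$$\nu\int\nabla w\cdot\nabla\varphi+\int\varphi\,\mathcal T(w-2y)=\int h\varphi\qquad\text{for all }\varphi\in\mathcal H.\tag{3.4}$$

Constant test functions impose no condition. By uniqueness, $w$ is symmetric. Let $w_+$ be its value on $y=1$. Testing with functions of $y$ alone gives

$$\nu\langle w\rangle'=\langle vw\rangle.\tag{3.5}$$

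The error made by the shifted Rayleigh operator is

$$F=w_{\ne}-V\psi^I.$$

**The new state.** Apply Lemma 2 to each $F_k$. This gives a symmetric $\hat\theta$ and real numbers $\beta_c,\beta_s$ with

$$(\Delta-V)\hat\theta=F-(\beta_c\cos\alpha x+\beta_s\sin\alpha x)\phi.\tag{3.6}$$

Put $\tilde\beta=\beta_c+\varepsilon^2A(\Lambda+\alpha^2)$ and $b=\varepsilon^2A\phi'(1)\cos\alpha x+\hat\theta_y(x,1)$. Define

$$\hat\Omega=\mathcal W(g,b),\qquad\hat\mu=\langle w\rangle+\sigma+\mathcal S\sigma,\qquad\hat a=\Pi(a-\tilde\beta),\qquad\hat A=\Pi(A+\beta_s).$$

Here $\Pi$ is the nearest-point projection onto the allowed interval. Our map is

$$(\theta,\Omega,\mu,a,A)\longmapsto(\hat\theta,\hat\Omega,\hat\mu,\hat a,\hat A).$$

## 4. Estimates for the interior vorticity

The tool that removes the factor $1/\nu$ is testing with first integrals. By (3.3) and (3.4),

$$\int\nabla w\cdot\nabla\varphi=O(\nu^2\|\varphi\|_2)\qquad\text{if }\varphi\in\mathcal H\text{ and }\mathcal T\varphi=0.\tag{4.1}$$

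**Lemma 4.** *We have $\|\nabla w\|_2\lesssim\varepsilon^{1/2}$, $|w_+|\lesssim\varepsilon$ and $\|w\|_{H^2}\lesssim\nu^{-1}$. Moreover,*

$$\|\nabla w\|_2^2=4w_++O(\nu^2),\tag{4.2}$$

$$\big|\langle w\rangle(y)-w_+\mathbf 1_{y>a}\big|\lesssim\varepsilon^{3/2}(d+\varepsilon)^{-1/2}\qquad(0\le y\le1).\tag{4.3}$$

*Proof.* Let $[y_1,y_2]\subset[0,1]$ be an interval on which $d\ge r\ge M_0\varepsilon$, where $M_0$ is a large constant. We first prove

$$|\langle w\rangle(y_2)-\langle w\rangle(y_1)|\lesssim\varepsilon r^{-1/2}\|\nabla w\|_2+\nu^2.\tag{4.4}$$

Put $\eta=C_1\varepsilon^2/r$, with $C_1$ large, and choose $M_0$ so that $\eta\le r/2$. On $[y_1-\eta,y_2+\eta]\cap[-1,1]$ we have $|\partial_y\Psi^0|\gtrsim r$. So $\Psi^0$ is monotone there, and it changes by more than $\|\psi\|_\infty$ over any subinterval of length $\eta$.

Let $\Theta$ be the inverse of $\Psi^0|_{[y_1,y_2]}$, extended continuously by constants. Set $\varphi=\Theta(\Psi)$ over the enlarged interval, $\varphi=y_1$ below it, and $\varphi=y_2$ above it. The pieces match, so $\varphi\in\mathcal H$ and $\mathcal T\varphi=0$.

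Where $y_1<\varphi<y_2$, we have $\Psi^0(\varphi)=\Psi^0(y)+\psi$. Hence $|\varphi-y|<\eta$ there, and

$$|\nabla\varphi-\mathbf e_2|\le\frac{|\nabla\psi|+|\partial_y\Psi^0(y)-\partial_y\Psi^0(\varphi)|}{|\partial_y\Psi^0(\varphi)|}\lesssim\frac{\varepsilon}{d(y)}.$$

Elsewhere $\nabla\varphi=0$ almost everywhere. The sets $\{y_1<\varphi<y_2\}$ and $\{y_1<y<y_2\}$ differ by measure $O(\eta)$. Thus

$$\|\nabla\varphi-\mathbf 1_{[y_1,y_2]}\mathbf e_2\|_2\lesssim\varepsilon r^{-1/2}+\eta^{1/2}\lesssim\varepsilon r^{-1/2},$$

and (4.1) gives (4.4).

Apply (4.4) on $[0,a-M_0\varepsilon]$ and on $[a+M_0\varepsilon,1]$, and use Cauchy–Schwarz in between. Since $\langle w\rangle(0)=0$,

$$|w_+|\lesssim\varepsilon^{1/2}\|\nabla w\|_2+\nu^2.$$

Testing (3.4) with $w-2y$, and using $\langle h\rangle=0$, gives

$$\|\nabla w\|_2^2=4w_++O(\nu^2\|\nabla w\|_2).$$

These two relations prove the first two bounds and (4.2).

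For (4.3), use (4.4) on $[0,y]$ or $[y,1]$ with $r=d(y)$, and use Cauchy–Schwarz when $d<M_0\varepsilon$. Finally, $\nu\Delta w=\mathcal T(w-2y)-h$ is bounded in $L^2$, and $w$ is constant on the walls. This gives the $H^2$ bound. ∎

**Lemma 5.** *For $K,R\ge1$,*

$$\sum_k\|F_k\|_1\lesssim\varepsilon^2,\qquad\sum_{|k|>K}\|F_k\|_1\lesssim\varepsilon^2K^{-1/6},\qquad\|F_k\|_{L^1(d>R\varepsilon)}\lesssim\varepsilon^2R^{-1/2},\tag{4.5}$$

$$\sum_k|k|^{1/2}\|F_k\|_{L^2(|y|>y_0)}\lesssim\varepsilon^{5/2}L^{1/2}.\tag{4.6}$$

*Proof.* The function $\Phi=Ww_x+2\psi^I_x$ belongs to $H^1_0(D)$. The equation for $w$ reads

$$\Phi=\nu\Delta w+\big(h-2\psi^B_x+\psi_xw_y\big)-(m'+\psi_y)w_x.\tag{4.7}$$

The middle term is $O(\varepsilon^{5/2})$ in $L^2$.

Put $\ell=\varepsilon^{15/8}$. Take a cutoff $\chi(y)$ that vanishes for $d\le\ell/2$, equals one for $d\ge\ell$, and satisfies $|\chi'|\lesssim1/\ell$. On its support,

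$$|(m'+\psi_y)w_x|\lesssim\big(\varepsilon^{1/2}+\varepsilon^2L^2/d\big)\big(|\Phi|+\varepsilon^2\big).$$

The first factor is $o(1)$ in $L^\infty$ and $O(\varepsilon^{1/2})$ in $L^2$ on that set. Hence

$$\|\chi(m'+\psi_y)w_x\|_2\le o(1)\|\chi\Phi\|_2+C\varepsilon^{5/2}.$$

Next, $\int\chi^2W\nabla w\cdot\nabla w_x=0$, so

$$\int\chi^2\Phi\,\Delta w=-\int2\chi\chi'w_y\Phi-\int\chi^2\big(W'w_xw_y+2\nabla w\cdot\nabla\psi^I_x\big).$$

Since $\|\psi^I\|_{H^2}\lesssim1$, this is $O(\ell^{-1}\|\chi\Phi\|_2+1)$. Multiply (4.7) by $\chi^2\Phi$ and use $\nu=\varepsilon^6$. We obtain $\|\chi\Phi\|_2\lesssim\varepsilon^{5/2}$.

Now $WF_x=\Phi-(2+WV)\psi_x^I$. From (2.5), (3.1) and Lemma 4,

$$\|d\,F_x\|_{L^2(d>\ell)}\lesssim\varepsilon^{5/2},\qquad\|\nabla F\|_2\lesssim\varepsilon^{1/2},\qquad\|F_{xx}\|_2\lesssim\nu^{-1}.\tag{4.8}$$

The first two bounds are where the shift must have size $\varepsilon$. They say that the numbers

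$$\tau_k=\varepsilon^{-5/2}|k|\,\|d\,F_k\|_{L^2(d>\ell)}+\varepsilon^{-1/2}\big(\|F_k'\|_2+|k|\|F_k\|_2\big)$$

satisfy $\sum_k\tau_k^2\lesssim1$. For $r\ge\ell$, Cauchy–Schwarz gives

$$\|F_k\|_{L^1(d>r)}\lesssim r^{-1/2}\varepsilon^{5/2}|k|^{-1}\tau_k.$$

This proves the last bound in (4.5).

If $|k|\le\varepsilon^{-7/4}$, choose $r=\varepsilon|k|^{-1/2}\ge\ell$. The inequality

$$\|F_k\|_{L^1(d<r)}\lesssim\|F_k\|_{L^1(r<d<2r)}+r^{3/2}\|F_k'\|_2$$

then gives $\|F_k\|_1\lesssim\varepsilon^2|k|^{-3/4}\tau_k$.

If $|k|>\varepsilon^{-7/4}$, choose $r=\ell$ and use $\|F_k\|_{L^1(d<\ell)}\lesssim\ell^{1/2}\|F_k\|_2$. This gives $\|F_k\|_1\lesssim\varepsilon^{23/16}|k|^{-1}\tau_k$. Since $\frac{23}{16}+\frac7{12}>2$, in both cases

$$\|F_k\|_1\lesssim\varepsilon^2|k|^{-2/3}\tau_k.$$

Cauchy–Schwarz in $k$ proves the rest of (4.5).

In (4.6), the modes $|k|\le\nu^{-2}$ contribute at most $C\varepsilon^{5/2}\sum|k|^{-1/2}\tau_k\lesssim\varepsilon^{5/2}L^{1/2}$. The other modes contribute at most $C\nu^2\|F_{xx}\|_2\lesssim\nu$. ∎

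## 5. The critical layer

For $f\in C^1(\mathbb T)$, put

$$s_0=-\min f,\qquad I(s)=\big\langle\sqrt{s+f}\,\big\rangle\quad(s\ge s_0),\qquad J[f]=\lim_{s\to\infty}\Big(4\sqrt s-2\int_{s_0}^s\frac{dt}{I(t)}\Big).$$

The integral converges at $s_0$ because $I(s)\ge\sqrt{s-s_0}$. By scaling, $J[t\cos\alpha x]=\sqrt t\,J_*$ for $t>0$.

**Proposition 6.** *Take any sequence $\nu\to0$ and any corresponding states. Along a subsequence, $\psi(\cdot,a)/(a\varepsilon^2)$ converges uniformly to some $f\in C^1(\mathbb T)$, and*

$$w_+/\varepsilon\to J[f],\qquad\varepsilon^{-2}\|F_k\|_{H^{-1}}\to0\quad\text{for each }k\neq0.$$

No nondegeneracy of $f$ is assumed.

*Proof.* **Step 1: compactness.** Write $y=a+\varepsilon Y$ and set

$$\zeta^\varepsilon=\frac w\varepsilon,\qquad q^\varepsilon=\zeta^\varepsilon-2Y,\qquad E^\varepsilon=\frac{\Psi^0(a)-\Psi}{a\varepsilon^2}.$$

Pass to a subsequence along which $a$ converges and $w_+/\varepsilon\to J$. Since $\sum|k||\psi_k(a)|\lesssim\varepsilon^2$, we may also assume that $\psi(\cdot,a)/(a\varepsilon^2)\to f$ uniformly, with $\sum|k||f_k|<\infty$. By (3.1), on bounded sets,

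$$E^\varepsilon\to E:=Y^2-f(x)\ \text{ and }\ E^\varepsilon_Y\to2Y\ \text{ uniformly},\qquad E^\varepsilon_x\to-f'\ \text{ weakly-* in }L^\infty.$$

By Lemma 4, $\zeta^\varepsilon_Y$ is bounded in $L^2$ and $\langle\zeta^\varepsilon\rangle$ is bounded in $L^\infty$. From $w_{\ne}=F+V\psi^I$ and (4.5), the series $\sum_k\|\zeta^\varepsilon_k\|_{L^1(-R,R)}$ is bounded and has uniformly small tails, for each $R$. In particular, each Fourier mode is bounded in $H^1_{loc}(\mathbb R)$.

After a further extraction, each mode converges locally uniformly, and $\zeta^\varepsilon\to\zeta$ in $L^1_{loc}$. Also $\zeta^\varepsilon$ and $\zeta^\varepsilon_Y$ converge weakly in $L^2_{loc}$. Put $q=\zeta-2Y$. By symmetry, (4.2) and (4.3),

$$\int_{\mathbb T\times\mathbb R}\zeta_Y^2\le2J,\qquad\langle\zeta\rangle(+\infty)=J,\qquad\langle\zeta\rangle(-\infty)=0.\tag{5.1}$$

The equation for $w$ becomes

$$-a\big[\partial_x(E^\varepsilon_Yq^\varepsilon)-\partial_Y(E^\varepsilon_xq^\varepsilon)\big]=\varepsilon^3(q^\varepsilon_{YY}+\varepsilon^2q^\varepsilon_{xx})+\varepsilon^{-2}h.$$

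Passing to the limit in distributions gives

$$2Yq_x+f'q_Y=0.\tag{5.2}$$

Hence $q\in H^1_{loc}(\{Y\ne0\})$. On each of the sets $\{E>s_0,\ \pm Y>0\}$, the pair $(x,E)$ is a $C^1$ coordinate system with range $\mathbb T\times(s_0,\infty)$. There (5.2) says that $q=G_\pm(E)$, with $G_\pm\in H^1_{loc}(s_0,\infty)$.

**Step 2: open streamlines.** Let $\Theta\in C^1(\mathbb R)$, with $\Theta(s_0)=0$ and $\Theta'$ compactly supported in $(s_0,\infty)$. Fix a large $R$. Define $\varphi=0$ for $Y\le0$, $\varphi=\Theta(E^\varepsilon)$ for $0\le Y\le R$, and $\varphi=\Theta(\infty)$ for $Y\ge R$.

For small $\varepsilon$, this is a first integral in $\mathcal H$. Also $\int_Dw_x\varphi_x=O(\varepsilon)$. So (4.1) gives in the limit

$$0=\int_{Y>0}\zeta_Y\,2Y\Theta'(E)\,dx\,dY=\int\Theta'(s)\big(2I(s)G_+'(s)+2\big)\,ds.$$

The same argument applies for $Y<0$. Therefore

$$G_\pm'=\mp1/I.\tag{5.3}$$

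Equivalently, the $x$-average of $\zeta_Y$ vanishes along each curve $Y=\pm\sqrt{s+f(x)}$ with $s>s_0$.

**Step 3: $q$ is even in $Y$ on the cat's eyes $\mathcal C=\{E<s_0\}$.** The function $p(x,Y)=q(x,Y)-q(x,-Y)$ solves (5.2) for $Y>0$, and so does $p^2$.

Let $x_0$ be a minimum point of $f$. For $x_0\le x\le x_0+2\pi/\alpha$, set $\xi=(x-x_0)(s_0-E)_+^2$. This function vanishes at both endpoints, so it is Lipschitz and compactly supported on $\mathbb T\times\mathbb R$. Multiply the equation for $p^2$ by $\xi$ and integrate over $Y>t>0$:

$$\int_{Y>t}2Yp^2(s_0-E)_+^2=-\int_{\mathbb T}f'(x)\,(p^2\xi)(x,t)\,dx.$$

Since $p(x,t)^2\le t\int_0^tp_Y^2\,dY$, the right side tends to zero with $t$. Thus $p=0$ in $\mathcal C$.

For almost every $x$, the function $q(x,\cdot)$ is continuous. It follows that $G_+(s_0)=G_-(s_0)$, also when $\mathcal C$ is empty. By (5.3), for large $R$,

$$\langle\zeta\rangle(R)-\langle\zeta\rangle(-R)=4R-2\Big\langle\int_{s_0}^{R^2-f}\frac{ds}{I(s)}\Big\rangle.$$

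Letting $R\to\infty$ and using (5.1), we get $J=J[f]$.

**Step 4: the vorticity is constant in $\mathcal C$.** By evenness, $\int_{\mathcal C}q_Y=0$. By Step 2, using the coordinates $(x,E)$, the integral of $\zeta_Yq_Y$ over $\{s_0<E<s\}$ vanishes. Since $\zeta_Y=q_Y+2$,

$$\int_{\mathcal C}q_Y^2=\int_{E<s}\zeta_Yq_Y=\int_{E<s}\zeta_Y^2-2\Big(4I(s)-2\int_{s_0}^s\frac{dt}{I(t)}\Big).$$

The expression in parentheses tends to $J$ as $s\to\infty$. By (5.1), the limit of the right side is at most zero. Hence $q_Y=0$ in $\mathcal C$, and

$$q=\text{const}-\operatorname{sgn}(Y)\int_{s_0}^{\max(E,s_0)}\frac{ds}{I(s)}.$$

In particular, $\zeta_k$ is odd in $Y$ for every $k\ne0$.

**Step 5: the error vanishes weakly.** Let $a_0$ be the limit of $a$. Locally uniformly in $Y$,

$$\varepsilon^{-1}F_k(a+\varepsilon Y)\to\zeta_k(Y)-\frac{4a_0Y}{4a_0^2Y^2+1}\,a_0f_k.$$

The limit is odd. So $\int_{|y-a|<R\varepsilon}F_k\,dy=o(\varepsilon^2)$ for each $R$, and by symmetry the same holds at $-a$.

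Let $\|\varphi\|_{H^1_0(-1,1)}\le1$. Then $\varphi$ is bounded in $C^{1/2}$, and (4.5) gives

$$\Big|\int F_k\varphi\Big|\lesssim\|F_k\|_{L^1(d>R\varepsilon)}+(R\varepsilon)^{1/2}\|F_k\|_1+o(\varepsilon^2)\lesssim\varepsilon^2R^{-1/2}+o(\varepsilon^2),$$

uniformly in $\varphi$. Let $\varepsilon\to0$ and then $R\to\infty$. ∎

## 6. Existence of a fixed point

**The map preserves $\mathcal K$.** The sequence in Proposition 6 is arbitrary. Hence $\|F_k\|_{H^{-1}}=o(\varepsilon^2)$ uniformly over $\mathcal K$, for each $k$. With the tail bound in (4.5), this gives $\sum_kn_k(F_k)=o(\varepsilon^2)$. Lemma 2 and (4.5)–(4.6) now yield

$$\|\hat\theta\|_X+|\beta_c|+|\beta_s|\lesssim\sum_k\Big(n_k(F_k)+L^{-1}\|F_k\|_1+|k|^{1/2}\|F_k\|_{L^2(|y|>y_0)}\Big)=o(\varepsilon^2).\tag{6.1}$$

By (3.6), (2.5) and (4.8), we have $\|\hat\theta\|_{H^2}\lesssim\|\Delta\hat\theta\|_2\lesssim\varepsilon^{1/2}$.

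By (3.3) and (6.1),

$$[g,b]\le\varepsilon^2\big(2\alpha A_*|\phi'(1)|+o(1)\big).$$

Lemma 3 then gives $\|\hat\Omega\|_B\le M\varepsilon^2$. It also gives the required bound on $z>z_*$, because $e^{-\gamma L^2}$ is smaller than every power of $\nu$. Finally, $\|\hat\mu\|_\infty\lesssim\varepsilon$ by (3.3) and (4.3). So the new state lies in $\mathcal K$ for all small $\nu$.

**The range is precompact.** Fix $\nu$. The function $F$ is bounded in $H^2$, so $\hat\theta$ is bounded in $H^4$. Such a set is precompact in $X\cap H^2$.

It follows that $b$ is bounded in $H^2(\mathbb T)$. Hence $t_k=\|g_k\|_1+k^2|b_k|$ is bounded in $\ell^2$. By (2.7) and interpolation, the $k$-th mode of $\hat\Omega$ is $O_\nu(|k|^{-1}t_k)$ in $B$ and $O_\nu(|k|^{-1/2}t_k)$ in $H^1$. The Fourier tails are therefore uniformly small in $B\cap H^1$. Each single mode is bounded in $W^{2,1}(-1,1)$, which embeds compactly in $H^1(-1,1)$.

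Finally, $\hat\mu$ is bounded in $H^1(-1,1)$, which embeds compactly in $C[-1,1]$.

**The map is continuous.** The functions $\Psi\in C^1$ and $g,h,\sigma'\in L^2$ depend continuously on the state. By (3.4), so does $w\in H^1$. Thus $\hat\mu$, $\hat a$, $\hat A$ and every Fourier mode of $\hat\theta$ and $\hat\Omega$ are continuous. Together with precompactness of the range, this gives continuity.

By Schauder's theorem, there is a fixed point for every small $\nu$.

## 7. Proof of the theorem

Take a fixed point and put

$$\omega=-2y+w+(1+\mathcal S)(\Omega+\sigma)\in H^1(D),\qquad c=c_a-m'(1).$$

By (3.2), (3.4) and Lemma 3,

$$(\mathcal T-\nu\Delta)\omega=h+(1+\mathcal S)(g+N)=0.$$

By (3.5), the definition of $\sigma$ and symmetry, $\nu\langle\omega\rangle'+2\nu=\langle v\omega\rangle$.

Since $b=\psi^I_y|_{y=1}$, Lemma 3 gives $\psi_y=0$ on the upper wall. By symmetry the same holds on the lower wall. Thus $\nabla\Psi=(0,-c)$ on both.

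Finally, (3.6), the eigenvalue equation for $\phi$, and $\mu=\hat\mu$ give

$$\Delta\Psi=\omega-(\tilde\beta\cos\alpha x+\beta_s\sin\alpha x)\phi.\tag{7.1}$$

To obtain (2.1), it remains to show that $\tilde\beta=\beta_s=0$.

### The speed

By (6.1), $\tilde\beta=\varepsilon^2\big(A(\Lambda+\alpha^2)+o(1)\big)$. By (2.4), this is positive if $a=a_+$ and negative if $a=a_-$. Either case contradicts $a=\Pi(a-\tilde\beta)$. So $a$ is interior and $\tilde\beta=0$.

It follows that $\Lambda\to-\alpha^2$ as $\nu\to0$. By Lemma 1, $a\to a_*$. Hence $c\to c_*$, $\phi\to\phi_*$ uniformly, and $\phi'(1)\to\phi_*'(1)$.

### The amplitude

By (3.1) and (6.1), uniformly in $D$,

$$\psi=\varepsilon^2\big(A\phi_*\cos\alpha x+o(1)\big),\qquad v=\varepsilon^2\big(\alpha A\phi_*\sin\alpha x+o(1)\big).\tag{7.2}$$

Multiply (7.1) by $v$ and integrate over $D$. We have $\int v\Delta\Psi=\int\nabla\psi_x\cdot\nabla\psi=0$. By (3.5), $\int vw=2\nu w_+$. By symmetry, $\int v\,\mathcal S\Omega=\int v\Omega$. This gives the exact identity

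$$\beta_s\int v\phi\sin\alpha x=2\Big(\nu w_++\int v\Omega\Big).\tag{7.3}$$

The integral on the left is positive by (7.2). Proposition 6 and (7.2) give

$$w_+=\varepsilon\big(J_*\sqrt{A/a_*}+o(1)\big).\tag{7.4}$$

To compute $\int v\Omega$, put

$$\Omega^\circ=\mathcal W\big(0,\varepsilon^2A\phi'(1)\cos\alpha x\big),\qquad\psi^\circ=\varepsilon^2A\phi\cos\alpha x+\mathcal G\Omega^\circ.$$

By (3.3), (6.1) and Lemma 3, $\|\Omega-\Omega^\circ\|_B+\|\psi-\psi^\circ\|_X=o(\varepsilon^2)$. The last bound in (2.6) therefore gives

$$\int v\Omega=-\int\psi^\circ_x\Omega^\circ+o(\varepsilon^7)=2\alpha\operatorname{Im}\int\psi^\circ_\alpha\overline{\Omega^\circ_\alpha}\,dy+o(\varepsilon^7).$$

Write $\lambda=\lambda_\alpha$ and $b_0=\varepsilon^2A\phi'(1)/2$. The formula in the proof of Lemma 3 gives

$$\Omega_\alpha^\circ=-b_0\lambda e^{-\lambda z}(1+O(\delta)).$$

The function $\psi^\circ_\alpha$ and its derivative vanish at $z=0$. For $y>y_0$, its second derivative is $-b_0\lambda e^{-\lambda z}+O(\varepsilon^2)$. So in that region

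$$\psi^\circ_\alpha=-b_0\int_0^z(1-e^{-\lambda t})\,dt+O(\varepsilon^2z^2).$$

The region $y\le y_0$ contributes an exponentially small amount. Integrating by parts,

$$\int\psi^\circ_\alpha\overline{\Omega^\circ_\alpha}\,dy=b_0^2\Big(\frac1{\bar\lambda}-\frac1{2\operatorname{Re}\lambda}\Big)+O(\varepsilon^4\delta^2).$$

Also $\operatorname{Im}(1/\bar\lambda)=-\delta(2\alpha c_*)^{-1/2}(1+o(1))$. Combining this with (7.4),

$$\nu w_++\int v\Omega=\varepsilon^7\Big(J_*\sqrt{A/a_*}-A^2\phi_*'(1)^2\sqrt{\alpha/(8c_*)}+o(1)\Big).\tag{7.5}$$

The leading expression is positive for $0<A<A_*$ and negative for $A>A_*$. By (7.3), $\beta_s>0$ if $A=A_*/2$, and $\beta_s<0$ if $A=2A_*$. Either case contradicts $A=\Pi(A+\beta_s)$. So $A$ is interior and $\beta_s=0$. Then (7.3) and (7.5) give $A\to A_*$.

### Conclusion

Now $\Delta\Psi=\omega\in H^1$, so $\Psi\in H^3$ and (2.1) holds. The expansion of $u_2=v$ is (7.2). In particular, the solution depends on $x$.

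For the first component,

$$u_1=c+\Psi_y=1-y^2-\int_{|y|}^1\mu+\psi_y.$$

By (4.3), $\|\sigma\|_1\lesssim\varepsilon^4$ and $|\psi_y|\lesssim\varepsilon^2L^2$,

$$u_1=1-y^2-w_+\big(1-\max(|y|,a)\big)+O(\varepsilon^{3/2}).$$

With (7.4), this is the stated expansion.

Finally, $\mathbf u-\mathbf U$ is divergence free and vanishes on the walls. The inequality $\|\Omega_k\|_2^2\le\|\Omega_k\|_1\|\Omega_k\|_\infty$ gives $\|\Omega\|_2\lesssim\delta^{-1/2}\|\Omega\|_B$. Hence

$$\|\mathbf u-\mathbf U\|_{H^1}\lesssim\|\omega+2y\|_2\lesssim\|\nabla w\|_2+\delta^{-1/2}\|\Omega\|_B+\|\sigma\|_\infty\lesssim\varepsilon^{1/2}=\nu^{1/12}.$$

This proves the theorem. ∎
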